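\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\begin{abstract}
We show that a very general hypersurface of any degree $d\ge 4$ and any dimension at least two, in characteristic different from two, carries non--effective zero--cycles of arbitrarily large degree over suitable extension fields. We also show that Coray's bound on the degrees of closed points has no analogue in any of these degrees and dimensions, and that both boundedness properties fail for geometrically rational threefolds. The main proof combines norms in Milnor $K$--theory with an explicit affine degeneration of quartics.
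\end{abstract}

\title{Unbounded zero--cycles on hypersurfaces of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Extending work of Coray \cite{Co}, Colliot-Th\'el\`ene \cite{CT} proved two boundedness theorems for zero--cycles on geometrically rational surfaces in characteristic zero. They concern the following properties of a projective $k$--variety $X$, in which $L$ runs through all extension fields of $k$.
\begin{itemize}
\item $X$ has {\sl bounded $CH_0$} if there is a $B$ such that every zero--cycle of degree at least $B$ on any $X_L$ is rationally equivalent to an effective one.
\item $X$ has a {\sl Coray bound} if there is a $B$ such that any $X_L$ with a zero--cycle of degree one has such a cycle supported on points of degree at most $B$.
\end{itemize}
He established the second property for all these surfaces and the first for those with a rational point (see \cite{V2} for improvements). He then asked what happens for rationally connected varieties of higher dimension. Voisin \cite{V3} found the first counterexamples: quartic threefolds need not have a Coray bound, and there are Fano hypersurfaces with unbounded $CH_0$. To our knowledge it has remained open whether these properties can fail for hypersurfaces of fixed degree and arbitrarily large dimension, or for geometrically rational varieties.

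We settle the problem for every degree $d\ge4$ in every dimension, and for geometrically rational varieties. The main proof has two ingredients. The first is an invariant of zero--cycles with values in Milnor $K$--theory. The number of symbols needed to write it gives a lower bound for the degree of an effective representative, as the rank of a two--form does in Mumford's theorem \cite{Mu}. The second is a degeneration of affine quartics to quadric bundles of large degree on which this invariant is defined.

For a variety $X$ and $\ell\ge 1$, the projections $X^\ell\to X$ give points $\delta_1,\ldots,\delta_\ell$ of $X$ over the function field of $X^\ell$. We put $\sigma_\ell=\delta_1+\ldots+\delta_\ell$.

\begin{theo}\label{main}
Let $k$ be a field of characteristic $\ne2$. Let $X\subset\PP^{N+1}_k$ be a hypersurface of degree $d\ge4$ and dimension $N\ge2$ whose coefficients are algebraically independent over the prime field. Let $\ell\ge1$ and $L=k(X^\ell)$. Then there is no congruence
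$$
\sigma_\ell\equiv z+c_L \pmod{2\,CH_0(X_L)}
$$
with $z$ effective of degree $<\ell$ and $c\in CH_0(X)$.
\end{theo}

The condition on $d$ is optimal, since on a cubic the chord construction reduces $\sigma_\ell$ to a single point modulo $2$ and constants. We do not decide whether cubics of higher dimension have the two boundedness properties.

\begin{coro}
Over an uncountable algebraically closed field of characteristic $\neq 2$, a very general hypersurface of degree $d\ge4$ and dimension $N\ge2$ has unbounded $CH_0$.
\end{coro}

{\em Proof.} Take a rational point $o$. By the theorem the cycle $\sigma_\ell-o$, of degree $\ell-1$, is not equivalent to an effective one. \hfill $\Box$\\

For Coray bounds the range of degrees and dimensions is the same.

\begin{theo}\label{coray}
For all $d\ge4$ and $N\ge2$ there is a smooth hypersurface $X\subset\PP^{N+1}_k$ of degree $d$ over a field of characteristic zero with the following property. For every $\ell\ge1$ there is an extension $L/k$ such that $X_L$ has a closed point of degree $\ell$, while every closed point of smaller degree has degree divisible by $d$. In particular $X$ has no Coray bound.
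\end{theo}

Colliot-Th\'el\`ene's theorems also fail one dimension higher under his own hypothesis of geometric rationality.

\begin{theo}\label{three}
\begin{enumerate}
\item There is a smooth projective threefold over $\QQ$, with a rational point and rational over $\QQ(\sqrt2)$, which has unbounded $CH_0$.
\item There is a smooth projective geometrically rational threefold $X$ over a field of characteristic zero such that every odd $\ell$ is the smallest odd degree of a closed point on some $X_L$. In particular $X$ has no Coray bound.
\end{enumerate}
\end{theo}

Several ideas come from the study of stable rationality. Specialization of zero--cycles is the method of Voisin \cite{V1} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}; for its use with affine degenerations compare Lange--Schreieder \cite{LS}. Our quadric bundles are modelled on those of Schreieder \cite{S}. From him we take the Pfister form, the square perturbed by a monomial, and the second degeneration to a bundle with a section.

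The case $\ell=1$ of Theorem \ref{main} implies that $X$ is not stably rational. We claim no priority for this consequence, for which see Hotchkiss \cite{H} in degree at least five and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} for quartics. We do not use these two papers and have not compared their degenerations with ours.

\section{The symbol map $\rho$}

\subsection{Long varieties}

Varieties are quasi--projective and geometrically integral. It is convenient to allow open varieties, where the degree is defined for cycles but not for their classes.

\begin{defi}
A $k$--variety $U$ is called long if there is no extension $k'/k$ and no $\ell\geq 1$ such that, with $L=k'(U^\ell)$, one has
\begin{equation}\label{rel}
\sigma_\ell\equiv z+c_L \pmod{2\,CH_0(U_L)}
\end{equation}
for an effective cycle $z$ of degree $<\ell$ and some $c\in CH_0(U_{k'})$.
\end{defi}

A relation (\ref{rel}) descends to a finitely generated subextension of $k'/k$, and it persists when $k'$ is enlarged. Taking composita, we see that $U$ is long if and only if its base change to any given extension field is long. A relation also restricts to open subsets. Hence a variety with a long dense open subset is long.

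\begin{lem}\label{spec}
Let $\mathcal U$ be a flat quasi--projective scheme over a discrete valuation ring $R$ whose two fibres are varieties. If the special fibre is long, so is the generic fibre.
\end{lem}

{\em Proof.} Suppose (\ref{rel}) holds on the generic fibre, with $k'$ finitely generated over the quotient field of $R$. Some discrete valuation ring with quotient field $k'$ dominates $R$, and we replace $R$ by it. The local ring $R_1$ of $\mathcal U\times_R\cdots\times_R\mathcal U$ ($\ell$ factors) at the generic point of the special fibre is a discrete valuation ring. Its quotient field is $L$, and its residue field $L_0$ is the function field of that special fibre.

The specialization map $CH_0(\mathcal U_L)\to CH_0(\mathcal U_{L_0})$ of \cite[20.3]{F} sends a closed point $P$ to the special fibre of its closure in $\mathcal U_{R_1}$. This closure is open in a finite flat $R_1$--scheme of rank $\deg P$. So $P$ goes to an effective cycle of degree at most $\deg P$. Moreover $\sigma_\ell$ goes to $\sigma_\ell$, and constant cycles go to constant cycles. We obtain a relation (\ref{rel}) on the special fibre. \hfill $\Box$

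\subsection{Milnor $K$--theory}

We use the norms $\Nm_{E/F}:K^M_n(E)\to K^M_n(F)$ of Bass--Tate and Kato \cite{BT,K}. They are transitive and satisfy the projection formula. We also need the following two properties \cite[Theorem 1.4, Proposition 2.2]{R}.

Let $F'/F$ be any extension, and let the local factors of $E\otimes_FF'$ have residue fields $E_i$ and lengths $m_i$. Then
\begin{equation}\label{bc}
\Nm_{E/F}(\xi)_{F'}=\sum_i m_i\,\Nm_{E_i/F'}(\xi_{E_i}).
\end{equation}
If $C$ is an integral curve over $L$ and $\zeta\in K^M_{n+1}(L(C))$, then
\begin{equation}\label{rec}
\sum_v \Nm_{L(v)/L}\,\partial_v\zeta=0,
\end{equation}
where $v$ runs through all places of $L(C)/L$ and $\partial_v$ is the tame symbol.

\subsection{The map $CH_0(U_L)\to K^M_n(L)/2$}

Let $U$ be a $k$--variety, let $a_1,\ldots,a_n\in\OO(U)^\times$, and put $\alpha=\{a_1,\ldots,a_n\}$. We say that $\alpha$ {\sl vanishes at infinity} if the following holds. For every complete discretely valued field $K\supset k$ with valuation trivial on $k$, and every point $Q\in U(K)\setminus U(\OO_K)$, one has $\alpha(Q)=0$ in $K_n^M(K)/2$.

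The next statement is a variant of the pairing between zero--cycles and unramified classes \cite{Me}.

\begin{prop}\label{rho}
If $\alpha$ vanishes at infinity, then $P\mapsto \Nm_{L(P)/L}\,\alpha(P)$ induces a homomorphism
$$
\rho:CH_0(U_L)\longrightarrow K^M_n(L)/2
$$
for every extension $L/k$.
\end{prop}

{\em Proof.} Let $C\subset U_L$ be a closed integral curve and $\varphi\in L(C)^\times$. Apply (\ref{rec}) to $\zeta=\{\varphi,a_1,\ldots,a_n\}$.

If $v$ has a centre $P$ on $C$, then the $a_i$ are units at $v$. By the projection formula $v$ contributes $v(\varphi)[L(v):L(P)]\,\rho(P)$. These terms add up to $\rho(\mathrm{div}\,\varphi)$. If $v$ has no centre on $C$, then $\alpha$ vanishes modulo $2$ over the completion at $v$, so $v$ contributes zero. \hfill $\Box$

\section{Symbols on quadric bundles}

The purpose of this section is Proposition \ref{long}, which provides an explicit series of long varieties.

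\subsection{The varieties $U_{n,r}$}

Let $k_0$ be a prime field of characteristic $\ne2$ and let $s$ be an indeterminate. Fix $n\ge2$ and $1\le r\le 2n-1$. Put
$$
p_i=x_1\cdots x_i,\qquad p=p_n,\qquad h=1+x_1+\ldots+x_n+p .
$$
Define monomials $z_{2i}=p_i$ for $0\le i\le n$ and $z_{2i-1}=x_{i+1}$ for $1\le i\le n-1$. Thus
$$
(z_0,z_1,\ldots,z_{2n-2})=(1,x_2,p_1,x_3,p_2,\ldots,x_n,p_{n-1}),\qquad z_{2n}=p .
$$
These monomials are squarefree and pairwise distinct. Let $U_{n,r}\subset\mathbb G_m^n\times\mathbb A^r$ be the hypersurface over $k_0(s)$ given by
\begin{equation}\label{eqU}
\sum_{j=1}^r z_{j-1}w_j^2+s\,p\,h^2-p^2=0 .
\end{equation}
It is geometrically integral. Indeed, the equation has the form $w_1^2=q$, and for $w_2=\ldots=w_r=0$ the function $q$ becomes $p(p-sh^2)$. This is not a square, because it vanishes to order one along $x_1=0$.

\subsection{Vanishing at infinity}

For $I\subset\{1,\ldots,n\}$ write $x^I=\prod_{i\in I}x_i$.

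\begin{lem}\label{pf}
Let $(K,v)$ be a complete discretely valued field of residue characteristic $\neq2$ containing $\sqrt{-1}$. Suppose that $\{x_1,\ldots,x_n\}\ne0$ in $K^M_n(K)/2$. Then for all $y_I\in K$
$$
v\Big(\sum_I x^Iy_I^2\Big)=\min_I v(x^Iy_I^2).
$$
\end{lem}

{\em Proof.} Otherwise the sum equals $\varepsilon x^Jy_J^2$ for some $J$ with $y_J\neq0$ and some $\varepsilon$ with $v(\varepsilon)>0$. Replacing $y_J$ by $y_J\sqrt{1-\varepsilon}$ gives a non--trivial zero of the Pfister form $\sum x^Iy_I^2$. The symbol of an isotropic Pfister form is zero in $K^M_n(K)/2$ by Elman--Lam \cite[Main Theorem 3.2]{EL}. \hfill $\Box$

\begin{lem}\label{inf}
Over an algebraically closed field $\kappa\supset k_0(s)$, the symbol $\alpha=\{x_1,\ldots,x_n\}$ on $U_{n,r}$ vanishes at infinity.
\end{lem}

{\em Proof.} Let $(x,w)$ be a $K$--point at which $\alpha\ne0$. We have to show that it is an $\OO_K$--point. The monomials of $h$ are distinct and squarefree, so Lemma \ref{pf} gives
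$$
v(h)=\min\big(0,v(x_1),\ldots,v(x_n),v(p)\big).
$$
Hence $2v(h)\le v(p)$, and equality forces $v(h)=v(p)=0$. In that case the $v(x_i)$ are non--negative with sum zero, so all $x_i$ are units.

Suppose some $x_i$ is not a unit. Then $v(p/h^2)>0$, and therefore
$$
sph^2-p^2=sph^2\Big(1-\frac{p}{sh^2}\Big)=p\,y^2
$$
for some $y\in K^\times$. Now (\ref{eqU}) reads $\sum z_{j-1}w_j^2+py^2=0$, contradicting Lemma \ref{pf}.

So all $x_i$ are units, and $\sum z_{j-1}w_j^2=p^2-sph^2$ is integral. By Lemma \ref{pf} once more, all $w_j$ are integral. \hfill $\Box$

\subsection{Norms}

In this subsection valuations may have any rank. A valued field is strictly henselian if it is henselian with separably closed residue field. Every valued field embeds in a strictly henselian one with the same value group.

\begin{lem}\label{norm}
Let $F$ be strictly henselian of residue characteristic $\ne2$, and let $E/F$ be finite. Then $\Nm_{E/F}$ maps each symbol in $K^M_n(E)/2$ to a symbol in $K^M_n(F)/2$.
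\end{lem}

{\em Proof.} Let $\Gamma_F\subset\Gamma_E$ be the value groups. All units of $E$ are squares, so $E^\times/2=\Gamma_E/2$. Since $-1$ is a square, a symbol $\{y_1,\ldots,y_n\}$ modulo $2$ depends only on $y_1\wedge\ldots\wedge y_n\in\Lambda^n(E^\times/2)$. We use induction on $[E:F]$.

If $[\Gamma_E:\Gamma_F]$ is odd, then $F^\times\to E^\times/2$ is surjective. Our symbol is the restriction of a symbol $\xi$ over $F$, and its norm $[E:F]\,\xi$ is $\xi$ or $0=\{1,\ldots,1\}$.

Otherwise there are $\gamma\in\Gamma_E\setminus\Gamma_F$ and $a\in F^\times$ with $2\gamma=v(a)$. Then $F(\sqrt a)$ is a quadratic subextension of $E/F$. By transitivity and induction we may assume $E=F(\sqrt a)$. In this case the image of $F^\times$ is a hyperplane in $E^\times/2$, so we may choose $y_2,\ldots,y_n\in F^\times$. The norm is then $\{\Nm_{E/F}\,y_1,y_2,\ldots,y_n\}$. \hfill $\Box$\\

For any valued field $F$ with value group $\Gamma$ there is a homomorphism
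$$
\lambda:K^M_n(F)/2\to\Lambda^n(\Gamma/2),\qquad\{y_1,\ldots,y_n\}\mapsto v(y_1)\wedge\ldots\wedge v(y_n),
$$
because $v(y)\wedge v(1-y)=0$. Exterior powers are taken over $\mathbb F_2$.

\begin{prop}\label{rank}
Let $L$ be a subfield of a valued field of residue characteristic $\ne2$ with value group $\Gamma$, and let $n\ge2$. Suppose that the values of $x_{ij}\in L^\times$ $(1\le i\le\ell,\ 1\le j\le n)$ are linearly independent in $\Gamma/2$. If
$$
\lambda\Big(\sum_{i=1}^\ell\{x_{i1},\ldots,x_{in}\}\Big)=\lambda\Big(\sum_\nu\Nm_{E_\nu/L}\,\xi_\nu\Big)
$$
for finite extensions $E_\nu/L$ and symbols $\xi_\nu$, then $\sum_\nu[E_\nu:L]\ge\ell$.
\end{prop}

{\em Proof.} We may assume that the ambient field is strictly henselian. Put $m=\sum[E_\nu:L]$. By (\ref{bc}) and Lemma \ref{norm}, the right side is a sum of at most $m$ decomposable vectors. So it lies in $\Lambda^nV$ for a subspace $V\subset\Gamma/2$ of dimension at most $nm$.

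Since $n\ge2$, each $v(x_{ij})$ is obtained from the left side by contraction with $n-1$ linear forms. Hence $V$ contains all $v(x_{ij})$, and $nm\ge n\ell$. \hfill $\Box$

\begin{prop}\label{long}
The variety $U=U_{n,r}$ is long.
\end{prop}

{\em Proof.} Suppose that (\ref{rel}) holds over a field $\kappa\supset k_0(s)$, which we may take algebraically closed. Let $x_{ij},w_{ij}\in L=\kappa(U^\ell)$ be the coordinates of $\delta_i$. The map $\rho$ exists by Proposition \ref{rho} and Lemma \ref{inf}, and it kills constant cycles because $K^M_n(\kappa)/2=0$. Thus
$$
\sum_{i=1}^\ell\{x_{i1},\ldots,x_{in}\}=\rho(z),
$$
and the right side is a sum of norms of symbols from extensions of total degree $\deg z<\ell$. It remains to find a valuation to which Proposition \ref{rank} applies.

Choose a valuation on $\kappa$ which is trivial on $k_0$ and has $v(s)>0$. Let $\Gamma_\kappa$ be its value group. The field $L$ is generated by the $w_{i1}$ over the rational function field $L_1$ in the $x_{ij}$ and the $w_{ij}$ with $j\ge2$. Order $\Gamma=\Gamma_\kappa\times\ZZ^{n\ell}$ lexicographically, with $\Gamma_\kappa$ dominant. Extend $v$ to the monomial valuation of $L_1$ for which the $v(x_{ij})$ are the standard basis of $\ZZ^{n\ell}$ and $v(w_{ij})=v(s)$ for $j\geq 2$.

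Equation (\ref{eqU}) shows that $w_{i1}^2/p(\delta_i)^2$ is an element of $L_1$ congruent to $1$ modulo the maximal ideal. It is therefore a square in the henselization of $L_1$, and $L$ embeds in this henselization. The $v(x_{ij})$ are independent in $\Gamma/2$, so Proposition \ref{rank} gives a contradiction. \hfill $\Box$

\section{Proof of Theorem \ref{main}}

We have to show that the generic hypersurface of degree $d$ and dimension $N$ over $k_0$ is long, since $X$ is a base change of it. Write
$$
N+1=n+r\qquad\text{with}\qquad n\ge2,\quad 2n-3\le r\le2n-1 .
$$
This is possible because $n+r$ takes the values $3n-3$, $3n-2$, $3n-1$. We shall degenerate an affine part of the generic hypersurface to $U_{n,r}$. The point is to build the monomial $p$, of degree $n$, one multiplication at a time, using only quartic terms.

Put $g=2n-3$ and take affine coordinates $x_1,\ldots,x_n,y_1,\ldots,y_r$. Define polynomials of degree at most one by
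$$
Z_0=1,\quad Z_2=x_1,\quad Z_{2i-1}=x_{i+1}\ \ (1\le i\le n-1),\quad Z_{2i}=y_{2i-3}\ \ (2\le i\le n).
$$
Set $y_0=Z_0Z_1$. For $1\le j\le g$ let
$$
G_j=Z_{j-1}\,y_j^2-2\,y_{j-1}Z_{j+1}\,y_j+y_{j-1}Z_jZ_{j+1}^2,\qquad e_j=3^{g-j}.
$$
Each $G_j$ has degree at most $4$. Let $f$ be the polynomial of degree $d$ in $x,y$ with indeterminate coefficients, and let $k_1$ be the field generated by these coefficients over $k_0(s)$. Over $k_1(t)$ consider
\begin{align*}
\Phi={}&\sum_{j=1}^g t^{-2e_j}G_j+\sum_{j=g+1}^rZ_{j-1}y_j^2\\
&+sZ_{2n}(1+x_1+\ldots+x_n+Z_{2n})^2-Z_{2n}^2+tf .
\end{align*}
Since $d\ge4$, this polynomial has degree $d$, and its coefficients are algebraically independent over $k_0$. So $\{\Phi=0\}$ is an affine part of a base change of the generic hypersurface.

Introduce $w_1,\ldots,w_r$ by
\begin{equation}\label{sub}
y_j=Z_jZ_{j+1}+t^{e_j}w_j\quad(1\le j\le g),\qquad y_j=w_j\quad(g<j\le r).
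\end{equation}
Only variables $y_i$ with $i<j$ occur in $Z_j$ and $Z_{j+1}$. Hence $(x,w)$ is a system of affine coordinates over $k_1(t)$, and all $y_j$ and $Z_j$ belong to $k_0[t,x,w]$.

\begin{lem}
In the coordinates $(x,w)$ one has $\Phi\in k_1[t,x,w]$, and $\Phi$ is congruent modulo $t$ to the left side of {\rm(\ref{eqU})}.
\end{lem}

{\em Proof.} We first check that $Z_j\equiv z_j$ modulo $t$. This is clear for odd $j$ and for $j=0,2$. For $i\ge2$, induction and (\ref{sub}) give
$$
Z_{2i}=y_{2i-3}\equiv Z_{2i-3}Z_{2i-2}\equiv x_i\,p_{i-1}=p_i .
$$
Next put $\eta_j=y_j-Z_jZ_{j+1}$. Then $\eta_0=0$, and $\eta_j=t^{e_j}w_j$ for $1\le j\le g$. Substituting $y_{j-1}=Z_{j-1}Z_j+\eta_{j-1}$ in $G_j$ yields
$$
G_j=Z_{j-1}\eta_j^2+\eta_{j-1}Z_{j+1}(Z_jZ_{j+1}-2y_j).
$$
For $j\ge2$ we have $e_{j-1}>2e_j$. So for all $1\le j\le g$ the term $t^{-2e_j}G_j$ is a polynomial in $t,x,w$ congruent to $z_{j-1}w_j^2$. The remaining terms of $\Phi$ reduce to $\sum_{j>g}z_{j-1}w_j^2+sph^2-p^2$. \hfill $\Box$\\

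Let $R=k_1[t]_{(t)}$ and $\mathcal U=\mathrm{Spec}\,R[x_1^{\pm1},\ldots,x_n^{\pm1},w_1,\ldots,w_r]/(\Phi)$. By the lemma $\mathcal U$ is flat over $R$, and its special fibre is $U_{n,r}\otimes k_1$. This fibre is long by Proposition \ref{long}. By Lemma \ref{spec} the generic fibre is long as well. It is a dense open subset of a base change of the generic hypersurface, which is therefore long. \hfill $\Box$

\section{Proof of Theorems \ref{coray} and \ref{three}}

\subsection{A threefold over $\QQ$}

We prove Theorem \ref{three}(1). In this subsection put $p=x_1x_2$ and $h=(1-x_1)(1-x_2)$, and let $U\subset\mathbb G_m^2\times\mathbb A^2$ be given over $\QQ$ by
$$
u^2-2y^2=p^2-25\,p\,h^2 .
$$
It is rational over $\QQ(\sqrt2)$ and has the rational point $(x_1,x_2,u,y)=(1,1,1,0)$. It is smooth, because the only critical value of $p/h^2$ on $\{ph\ne0\}$ is $1/16$. Let $X$ be a smooth projective compactification of $U$.

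\begin{lem}
The symbol $\alpha=\{2,x_1,x_2\}$ on $U$ vanishes at infinity.
\end{lem}

{\em Proof.} Take a $K$--point at which $\alpha\neq0$. Then $x_1$ and $x_2$ are not squares, so $v(1-x_i)=\min(0,v(x_i))$. If they are not both units, it follows that $2v(h)<v(p)$. The right side of the equation is then $-p$ times a non--zero square. This gives $\{2,-p\}=0$ and hence $\alpha=\{2,x_1,-p\}=0$, a contradiction.

So $x_1$ and $x_2$ are units. As $2$ is not a square in $K$, we have $v(u^2-2y^2)=2\min(v(u),v(y))$. Therefore $u$ and $y$ are integral. \hfill $\Box$\\

Fix a closed point $o\in X\setminus U$ and let $L=\QQ(U^\ell)$. We claim that $\sigma_\ell-o$ is not equivalent to an effective cycle on $X_L$. Since $\ell$ is arbitrary, this proves that $X$ has unbounded $CH_0$.

Otherwise $\sigma_\ell$ is equivalent on $U_L$ to an effective cycle $\sum P_\nu$ of degree $<\ell$. Let $x_{i1},x_{i2},u_i,y_i$ be the coordinates of $\delta_i$. Proposition \ref{rho} and the projection formula give $\{2\}\cdot\theta=0$ in $K^M_3(L)/2$, where
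$$
\theta=\sum_{i=1}^\ell\{x_{i1},x_{i2}\}-\sum_\nu\Nm_{L(P_\nu)/L}\{x_1(P_\nu),x_2(P_\nu)\}.
$$

Extend the $5$--adic valuation of $\QQ$ to the monomial valuation of $\QQ(x_{ij},y_i)$ with values in $\Gamma=\ZZ\times\ZZ^{2\ell}$, ordered lexicographically, for which $v(y_i)=v(5)=(1,0)$ and the $v(x_{ij})$ are the standard basis of $\ZZ^{2\ell}$. As in Proposition \ref{long}, the field $L$ embeds in the henselization $F$. The residue field is purely transcendental over $\mathbb F_5$. So $-1$ is a square in $F$, and there is a homomorphism $\chi:F^\times\to\mathbb F_2$ with $\chi(2)=1$.

For linear forms $\mu,\mu'$ on $\Gamma/2$ consider the alternating form $\chi\wedge(\mu\circ v)\wedge(\mu'\circ v)$ on $F^\times/2$. It vanishes on every triple $(a,1-a,b)$. This is clear if $a$ and $1-a$ are both units. If they are not, then one of $a$, $1-a$, $a(1-a)$ is a square.

The form thus defines a functional on $K^M_3(F)/2$, whose value on $\{2\}\cdot\theta$ is $(\mu\wedge\mu')(\lambda(\theta))$. Hence $\lambda(\theta)=0$, which contradicts Proposition \ref{rank}. \hfill $\Box$

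\subsection{Points on generic surfaces}

Let $K\subset\mathbb C$ be generated over $\QQ$ by the algebraically independent coefficients of a form $f$. Let $W$ be one of the following surfaces over $K$:
\begin{itemize}
\item[(a)] the surface $f(x_0,\ldots,x_3)=0$ of degree $d\ge4$;
\item[(b)] the double plane $u^2=f(x_0,x_1,x_2)$ with $f$ a sextic; here we put $d=2$.
\end{itemize}
In both cases $W$ has a non--zero holomorphic two--form $\omega$ and no non--zero holomorphic one--form, and the hyperplane class $H$ satisfies $\deg H^2=d$. Let $\Delta\subset W\times W$ be the diagonal. In case (b), let $\Delta'$ be the graph of the covering involution. The following lemma is standard.

\begin{lem}\label{fr}
The group $CH^2(W\times W)$ is generated by $H_1^2$, $H_1H_2$, $H_2^2$, $\Delta$ and, in case {\rm(b)}, $\Delta'$.
\end{lem}

{\em Proof.} Let $\mathcal W\to A$ be the universal family over the affine space of all forms. Put $\PP=\PP^3$ in case (a) and $\PP=\PP^2$ in case (b). A form can take arbitrary values at two distinct points. So over the complement of the diagonal, $\mathcal W\times_A\mathcal W\to\PP\times\PP$ is a vector bundle in case (a), and an affine bundle over a vector bundle in case (b).

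The Chow groups of this open part are therefore generated by monomials in $H_1,H_2$, and the same holds for its generic fibre over $A$. The complement of that fibre in $W\times W$ is $\Delta$, respectively $\Delta\cup\Delta'$. The localization sequence finishes the proof. \hfill $\Box$\\

We now apply Mumford's rank argument \cite{Mu}; compare \cite{V3}.

\begin{prop}\label{surf}
Let $L=K(\mathrm{Sym}^\ell W)$. Then $W_L$ has a closed point of degree $\ell$, and every closed point of degree $m<\ell$ satisfies $d\mid m$.
\end{prop}

{\em Proof.} The tautological cycle is a closed point of degree $\ell$. A closed point of degree $m$ spreads out to an effective cycle $Z$ of codimension two on $W^\ell\times W$. It has degree $m$ over $W^\ell$ and is invariant under the symmetric group.

Over $\mathbb C$ consider the holomorphic two--form $Z^*\omega$ on $W^\ell$. Near a general point it is the sum of the pull--backs of $\omega$ along the $m$ branches of $Z$, so its rank is at most $2m$. On the other hand, the K\"unneth formula and symmetry give $Z^*\omega=\sum_i\mathrm{pr}_i^*\omega'$ for a holomorphic two--form $\omega'$ on $W$. If $\omega'\ne0$, this has generic rank $2\ell$. Since $m<\ell$, we conclude that $Z^*\omega=0$.

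Pull $Z$ back along the small diagonal $W\to W^\ell$. The resulting class in $CH^2(W\times W)$ has degree $m$ over the first factor and annihilates $\omega$. By Lemma \ref{fr} it equals
$$
a\Delta+a'\Delta'+b_0H_1^2+b_1H_1H_2+b_2H_2^2,
$$
where $a'=0$ in case (a). This class multiplies $\omega$ by $a-a'$, so $a=a'$. Hence $m=2a'+b_2d$, which is divisible by $d$ in both cases. \hfill $\Box$

\subsection{Adding variables}

We prove Theorem \ref{coray}. With $f$ as in (a), let $X$ be the smooth hypersurface
$$
f(x)+t_1y_1^d+\ldots+t_{N-2}\,y_{N-2}^d=0
$$
over $k=K(t_1,\ldots,t_{N-2})$. Take $L$ as in Proposition \ref{surf} and extend scalars to $L((t_1))\cdots((t_{N-2}))$. The closed point of degree $\ell$ on $W\subset X$ remains a closed point.

By induction it suffices to prove the following. If all closed points of degree $<\ell$ on a hypersurface $f=0$ of degree $d$ over a field $L$ have degree divisible by $d$, then the same holds for $f(x)+ty^d=0$ over $L((t))$.

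Let $(x:y)$ be a point over an extension $E/L((t))$ of degree $<\ell$. Let $v$ be the normalized valuation of $E$, let $\bar E$ be the residue field, and put $e=v(t)$. Then $[E:L((t))]=e\,[\bar E:L]$, and we are done if $d\mid e$. Otherwise scale $x$, which is non--zero, to a primitive integral vector. Then $f(x)=-ty^d$ is integral, and it is not a unit because $d\nmid e$. So $x$ reduces to an $\bar E$--point of $f=0$. Hence $d$ divides $[\bar E:L]$. \hfill $\Box$\\

Finally we prove Theorem \ref{three}(2). With $f$ as in (b), let $X\to\PP^2$ be the conic bundle
$$
u^2-ty^2=f(x)\,w^2
$$
over $K(t)$, where $u$ and $y$ have weight three in $x$. It is smooth because the sextic is smooth, and it is rational over $K(\sqrt t)$. It contains $W$ as the locus $y=0$. For odd $\ell$ and $L$ as in Proposition \ref{surf}, it therefore has a closed point of degree $\ell$ over $L((t))$.

Suppose it has a point over an extension $E/L((t))$ of odd degree $<\ell$, and scale $x$ to be primitive. Since $v(t)$ is odd, the terms $u^2$ and $ty^2$ cannot have the same finite valuation. Thus $w\ne0$, and we may take $w=1$. Both terms are then integral, and $ty^2$ lies in the maximal ideal. Reduction gives a point of $W$ over $\bar E$, which has odd degree $<\ell$ over $L$. This contradicts Proposition \ref{surf}. \hfill $\Box$

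\end{document}
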